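\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bu}{\mathbf u}
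\title[Area laws and the Widom scale from thermodynamics]{Area laws and the Widom scale for interacting ground states from low-temperature thermodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We bound the entanglement entropy of a ground state of an arbitrary
finite-range lattice Hamiltonian by an integral of its log-partition
function. The bound holds for spins and for interacting fermions, in every
dimension, without a spectral gap. On a $d$-dimensional torus of side $N$,
suppose that the thermal entropy per site is $O(T^\gamma)$ for $T\ge1/N$.
If $\gamma=1$, as expected in a metal, the entropy of a macroscopic region,
averaged over its translates, is $O(N^{d-1}\log N)$. This is the order
given by Widom's formula for free fermions. If $\gamma>1$, the entropy
obeys the area law $O(N^{d-1})$. The logarithm and the threshold
$\gamma=1$ are both optimal. The proof bounds the mutual information of
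two regions at distance $\ell$ by the log-partition function at inverse
temperature about $\ell$. It uses a Lieb--Robinson bound for joint
observables of the two regions and an exchange identity at short complex
times.
\end{abstract}
\maketitle

\section{Introduction}

A Fermi surface enhances the area law for entanglement entropy by one
logarithm. For free fermions this follows from Widom's trace formula,
which Ma and Zheng \cite{MZ} recently established for Schr\"odinger
operators with a variable potential. Their result, like its
predecessors, rests on the fact that the entropy of a free ground state
is the trace of a function of a one-particle operator. Once the particles
interact, no such operator is available.

The order of the entropy is nevertheless expected to have an explanation
that survives interactions. Swingle and Senthil \cite{SS} and Swingle and
McGreevy \cite{SM} argued that matter at distance $\ell$ from the
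boundary of a region contributes as if it were at a temperature set by
$\ell$, namely $1/\ell$ when the dispersion is linear. A thermal entropy
linear in $T$ should then produce at most the Widom logarithm, and a
higher power of $T$ should restore the area law.

We prove the upper bound predicted by this picture for all finite-range
lattice Hamiltonians. The only information about the model that enters is
its partition function.

\subsection{Assumptions and the main result}

Let $\Lambda$ be a finite connected graph of degree at most $\Delta$, with
$|\Lambda|\ge2$. Each site carries either a spin space $\mathbb C^q$ or
$\log_2q$ fermionic modes, where $q\ge2$. Let $\cA_X$ be the algebra
generated by the degrees of freedom in $X\subset\Lambda$. We consider
\[
 H=\sum_{\operatorname{diam}X\le r}h_X-E_0,\qquad
 h_X=h_X^*\in\cA_X,\qquad \|h_X\|\le J,
\]
where $r\ge1$ is an integer and $E_0$ is chosen so that the lowest
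eigenvalue of $H$ is zero. Let $\psi$ be any unit vector with $H\psi=0$.
For fermions, each $h_X$ is even and $\psi$ has definite parity.

Write $S(X)$ for the von Neumann entropy of $\psi$ restricted to $\cA_X$,
and put
\[
 F(\beta)=\log\Tr e^{-\beta H},\qquad
 \beta_\ell=\frac{\ell}{\log(\ell+2)}.
\]
The function $F$ is nonnegative and nonincreasing. It is at most the
entropy $F(\beta)-\beta F'(\beta)$ of the Gibbs state. Constants $C,c>0$
depend only on $\Delta,q,r,J$ and on parameters declared to be fixed.
They never depend on $\Lambda$ or $\psi$.

\begin{theorem}[Thermodynamic bound on entanglement]\label{thm:main}
Let $f:\Lambda\to\R$ be $1$-Lipschitz for the graph distance, and let
$L\ge1$ be an integer with $\max f-\min f\le L$. Then
\begin{align}
 \int_\R S(\{f\le t\})\,dt
 &\le C\int_0^LF(\beta)\,d\beta+C|\Lambda|\log|\Lambda|,
 \label{eq:main-a}\\
 \int_\R S(\{f\le t\})\,dt
 &\le C\int_0^{\beta_L}F(\beta)\log(\beta+2)\,d\beta.
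 \label{eq:main-b}
\end{align}
\end{theorem}

The left side adds the entropies across a family of parallel cuts, whose
areas add up to $O(|\Lambda|)$. Thus a bound $O(|\Lambda|)$ is an area
law. The first inequality is adapted to the Widom scale and the second to
the area law.

\subsection{Entanglement entropy on the torus}

Let $\Lambda=\Z_N^d$ with $d\ge1$, and put
\[
 \bar S(X)=N^{-d}\sum_{y\in\Lambda}S(X+y).
\]
If the state is translation invariant, then $\bar S=S$. This is the case
for the unique ground state of a translation-invariant Hamiltonian. For
fixed $\gamma,K>0$ and a number $\Gamma\ge0$, which may depend on $N$,
consider the condition
\begin{equation}\label{eq:hyp}
 F(\beta)\le KN^d\beta^{-\gamma}+\Gamma\qquad(0<\beta\le N).
\end{equation}
It holds with $\Gamma=0$ if the thermal entropy per site is at most
$KT^\gamma$ for $T\ge1/N$. The term $\Gamma$ allows for degenerate or
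nearly degenerate ground states.

\begin{corollary}[Area law and Widom scale]\label{cor:torus}
Fix an open set $\Omega\subset\R^d/\Z^d$ with $C^1$ boundary, and let
$\Omega_N=\{x\in\Lambda:x/N\in\Omega\}$. Under \eqref{eq:hyp},
\[
 \bar S(\Omega_N)\le C\Gamma+C
 \begin{cases}
  N^{d-1},&\gamma>1,\\
  N^{d-1}\log N,&\gamma=1,\\
  N^{d-\gamma},&0<\gamma<1.
 \end{cases}
\]
The same bounds hold for every rectangular box in $\Lambda$.
\end{corollary}

The value $\gamma=1$ is the one expected for Fermi liquids and for
conformally invariant chains. The value $\gamma=d$ is expected for
linearly dispersing Goldstone modes, Dirac points and conformal critical
points. At and above that value we can also treat small regions.

\begin{corollary}[Small cubes]\label{cor:cubes}
Let $Q_L$ be a cube of side $1\le L\le N$. Under \eqref{eq:hyp},
\[
 \bar S(Q_L)\le C\Gamma+C
 \begin{cases}
  L^{d-1},&\gamma>d,\\
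  L^{d-1}+\log^{d+1}N,&\gamma=d\ge2.
 \end{cases}
\]
\end{corollary}

\subsection{Mutual information at a distance}

These results follow from a bound on the mutual information
$I(A:B)=S(A)+S(B)-S(A\cup B)$. For an integer $m\ge1$, put
\[
 F_m(\beta)=\sup_{0<\delta\le1}\delta^mF(\delta\beta).
\]
If \eqref{eq:hyp} holds and $m\ge\gamma$, then it also holds with $F_m$
in place of $F$.

\begin{theorem}[Mutual information]\label{thm:MI}
Fix $m\ge1$. Let $A,B\subset\Lambda$ satisfy $\dist(A,B)\ge\ell\ge1$.
Then
\begin{align}
 I(A:B)&\le CF_m(\ell)+C\log|\Lambda|
 &&\text{if }\ell\ge C\log|\Lambda|,\label{eq:MI-a}\\
 I(A:B)&\le CF_m(\beta_\ell)
 &&\text{for every }\ell.\label{eq:MI-b}
\end{align}
\end{theorem}

The sets $A$ and $B$ are arbitrary. In the applications each of them is a
union of many components and may occupy a fixed fraction of $\Lambda$.

\subsection{Sharpness and limitations}

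Section~\ref{sec:examples} shows that the bounds for $\gamma\le1$ in
Corollary~\ref{cor:torus} are attained. In particular, the area law
cannot be extended to $\gamma=1$.

The results are upper bounds and do not identify the Widom coefficient of
an interacting system. Theorems~\ref{thm:main} and~\ref{thm:MI} are
unconditional. In the corollaries, \eqref{eq:hyp} plays the role that the
gap plays in other area laws, and we do not verify it for a particular
interacting metal. It concerns the finite system, not only its
thermodynamic limit.

\subsection{Previous results and proof strategy}

The enhanced area law for free fermions goes back to Wolf \cite{Wolf} and
Gioev and Klich \cite{GK}. Its coefficient was established by Leschke,
Sobolev and Spitzer \cite{LSS}, using Sobolev's proof \cite{Sobolev} of
Widom's conjecture. Variable potentials are treated in \cite{DL,MZ}, and
\cite{PS} surveys area laws for free fermions.

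For interacting systems, Hastings \cite{H1D} derived the area law from a
gap in dimension one. In dimension two it is known for locally gapped
frustration-free systems \cite{AAG}, and the recent preprint \cite{OAI}
obtains it from a global gap. A gap and \eqref{eq:hyp} are different
hypotheses, and we do not recover those theorems.

The closest earlier works bound entanglement by the density of low-lying
states: see Hastings \cite{Hth}, Masanes \cite{Masanes}, Brand\~ao and
Cramer \cite{BC}, and Garratt and Abanin \cite{GA}. In \cite{BC}, an
exponentially small heat capacity gives an area law up to a logarithm,
and a power law gives a subvolume bound. The simplest argument of this
kind inserts the product of the reduced states of $X$ and $X^c$ into the
Gibbs variational principle, which gives
\[
 2S(X)\le F(\beta)+C\beta|\partial X|.
\]
Under \eqref{eq:hyp} with $\Gamma=0$, the resulting bound is
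$N^{d-\gamma/(1+\gamma)}$. This is $N^{d-1/2}$ for a metal, and it
exceeds the area by a power of $N$ for every $\gamma$. We remove this
loss by using the equation $H\psi=0$ together with the finite speed of
propagation.

\emph{Large distances.}
The functions $\langle\psi,be^{izH}a\psi\rangle$ and
$\langle\psi,ae^{-izH}b\psi\rangle$ are bounded in opposite half-planes
and nearly agree for real $|z|\le c\ell$. Joining them is Fredenhagen's
argument for clustering \cite{Fred}; see \cite{HK} for clustering on the
lattice. In relativistic field theory the same mechanism relates
phase-space bounds to the split property and to entanglement
\cite{BW,BDL,HS}. On a lattice, the Lieb--Robinson error \cite{LR}
cannot be summed over the exponentially many pairs $(a,b)$ needed to
detect an entropy. Section~\ref{sec:LR} proves a bound for the entire sum,
by an argument related to the multi-commutator estimates of \cite{BP}.
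Section~\ref{sec:large} deduces \eqref{eq:MI-a}.

\emph{All distances.}
For $\ell\ll\log|\Lambda|$ the propagation errors are not small in norm.
In Section~\ref{sec:all} we divide the space between $A$ and $B$ into
layers of width $O(\log\ell)$. Each layer has a transfer operator whose
Schatten norms are controlled by those of $e^{-sH}$ for small $s$, and
H\"older's inequality adds up the inverse temperatures. A relation between
transfer operators and excitation energies was studied for matrix product
states in \cite{Zauner}. The factorization of $e^{sH}$ that we use is
that of \cite{HHKL}, taken at complex time.

\emph{Summation over scales.}
Section~\ref{sec:global} compares periodic arrays of slabs of widths $w$
and $2w$. This doubling argument is in the spirit of \cite{H1D}. The
corollaries are proved in Section~\ref{sec:torus}.

\section{Monomials, tensor factors, and a contour}
\label{sec:prelim}

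For spins, a \emph{monomial} is a tensor product of operators $U^jV^k$,
where $U,V$ are the shift and clock matrices on $\mathbb C^q$. For
fermions, it is an ordered product of distinct Majorana operators.
Monomials are unitary and form a basis of $\cA_\Lambda$, with $q^2-1$
nontrivial ones on each site. Up to phases, they commute and their
products are monomials. Write $|u|$ for the number of sites in $\supp u$.
Then
\[
 H=\mathrm{const}+\sum_{u\in\cU}H_uu,\qquad
 \sum_{u:\,x\in\supp u}|H_u|\le J'\quad(x\in\Lambda).
\]
Every $u\in\cU$ has diameter at most $r$ and size $1\le|u|\le n_0$. Here
$J'$, $n_0$ and the number of elements of $\cU$ containing a given site
are bounded by constants. For fermions the elements of $\cU$ are even. In
both cases, $u\in\cU$ commutes with $\cA_X$ if its support misses $X$.

An ordered partition of $\Lambda$ determines a tensor factorization of the
Hilbert space; for fermions we use the Jordan--Wigner transformation in
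that order. If $X$ is a union of initial parts, $\cA_X$ consists of all
operators on the corresponding factors. If $X$ is a union of consecutive
parts, $S(X)$ is the entropy of the reduced density matrix $\rho_X$ on
those factors. Indeed, the two algebras have the same even elements, and
odd elements have zero expectation. By choosing suitable orders, we see
that strong subadditivity \cite{LRuskai} and purity give, also for
fermions,
\begin{equation}\label{eq:SSA}
 S(X\cap Y)+S(X\cup Y)\le S(X)+S(Y),\qquad S(X)=S(X^c).
\end{equation}
Given disjoint $A,B$, we put $M=\Lambda\setminus(A\cup B)$ and use the
order $A,M,B$. An operator on the factor $\cH_B$ then commutes with
$\cA_{A\cup M}$, and
\[
 I(A:B)=S(A)+S(B)-S(M).
\]

The function $F_m$ is nonincreasing. Since
$F(\beta)\ge|\Lambda|(\log q-C\beta)$, for $0<\delta\le1$ we have
\begin{equation}\label{eq:Fm}
 F_m(\delta\beta)\le\delta^{-m}F_m(\beta),\qquad
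 \frac{c|\Lambda|}{(1+\beta)^m}\le F_m(\beta)
 \le\frac m{\beta^m}\int_0^\beta F(s)s^{m-1}\,ds.
\end{equation}

Put $\theta=\pi/(6m)$. On the strip $|\Im w|\le\theta$ we have
$|\tanh w|\le1$, and for real $t$
\[
 \pm\Im\tanh(t\pm i\theta)
 =\frac{\sin2\theta}{\cosh2t+\cos2\theta}\ge ce^{-2|t|}.
\]
Hence, for each fixed $c_1>0$,
\begin{equation}\label{eq:contour}
 F\bigl(c_1\beta\,|\Im\tanh(t\pm i\theta)|\bigr)\le Ce^{2m|t|}F_m(\beta).
\end{equation}
We write $\|\cdot\|_{\fS_p}$ for Schatten norms and $\|\cdot\|$ for the
operator norm.

\section{A Lieb--Robinson bound for joint observables}
\label{sec:LR}

Let $\alpha_t(O)=e^{itH}Oe^{-itH}$. The usual Lieb--Robinson bound would
give the next estimate with $\sum_i\|a_i\|\|b_i\|$ in place of $\|X\|$.

\begin{proposition}[Joint observables]\label{prop:LR}
There is a constant $v$ with the following property. Suppose that
$\dist(A,B)\ge\ell$, that $|\Lambda|e^{-\ell/2}\le1$, and that
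$|t|\le\ell/(4v)$. For every operator $X=\sum_ia_i\otimes b_i$ on
$\cH_A\otimes\cH_B$,
\[
 \Bigl\|\sum_i[b_i,\alpha_t(a_i)]\Bigr\|
 \le C|t|\,|\Lambda|e^{-\ell/2}\|X\|.
\]
\end{proposition}

\begin{proof}
We may assume $\|X\|=1$. The proof does not use the sign of $H$, so we may
also assume $t\ge0$.

\smallskip\noindent
\emph{Expansion at a moving boundary.}
For $0\le s\le\ell/(4v)$, the set
\[
 R_s=\{x:\dist(x,A)\le\ell/2+vs\}
\]
misses $B$. Let $H_s$ be the sum of the terms $H_uu$ supported in $R_s$;
it is self-adjoint. Let $\partial_s$ be the set of $u\in\cU$ meeting both
$R_s$ and its complement. Define automorphisms $\alpha^0_{t,s}$ by
$\frac d{dt}\alpha^0_{t,s}=i\ad_{H_t}\alpha^0_{t,s}$ and
$\alpha^0_{s,s}=\mathrm{id}$. They map $\cA_{R_s}$ into $\cA_{R_t}$.

Put $D_u=\Ad_u-\mathrm{id}$, where $\Ad_uO=uOu^*$. These maps are diagonal
in the monomial basis. They therefore commute with each other and preserve
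every $\cA_R$. Moreover $[u,O]=(D_uO)u$. For $O\in\cA_{R_s}$, Duhamel's
formula gives
\[
 \alpha_{t-s}(O)=\alpha^0_{t,s}(O)+i\int_s^t\sum_{u\in\partial_\sigma}
 H_u\,\alpha_{t-\sigma}\bigl(D_u\alpha^0_{\sigma,s}O\bigr)\,
 \alpha_{t-\sigma}(u)\,d\sigma.
\]
The operator $D_u\alpha^0_{\sigma,s}O$ lies in $\cA_{R_\sigma}$, so we can
iterate. We obtain the convergent expansion
\begin{equation}\label{eq:Dyson}
 \alpha_t(a)=\int\Phi_{\omega,t}(a)\,y_{\omega,t}\,d\omega,\qquad
 \Phi_{\omega,t}=\alpha^0_{t,s_n}D_{u_n}\cdots
 \alpha^0_{s_2,s_1}D_{u_1}\alpha^0_{s_1,0},
\end{equation}
for $a\in\cA_A$. Here $\omega$ runs over sequences with $n\ge0$,
$0<s_1<\dots<s_n<t$ and $u_j\in\partial_{s_j}$. The measure is
$d\omega=\prod_j|H_{u_j}|\,ds_j$, and $y_{\omega,t}$ is a unitary
independent of $a$. The empty sequence has mass one and
$y_{\emptyset,t}=1$.

Let $X_\omega(t)=\sum_i\Phi_{\omega,t}(a_i)\otimes b_i$, where the $b_i$
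act on an auxiliary copy of $\cH_B$ on which all the maps above act
trivially. Since $\Phi_{\omega,t}(a_i)\in\cA_{A\cup M}$, the operator
$\sum_ib_i\Phi_{\omega,t}(a_i)$ on the original space has the same norm as
$X_\omega(t)$. Thus \eqref{eq:Dyson} gives
\begin{equation}\label{eq:remainder}
 \Bigl\|\sum_ib_i\alpha_t(a_i)-\sum_ib_i\alpha^0_{t,0}(a_i)\Bigr\|
 \le\int_{\omega\ne\emptyset}\|X_\omega(t)\|\,d\omega.
\end{equation}

\smallskip\noindent
\emph{A closed system of inequalities.}
For $Y\subset\cU$, put $D_Y=\prod_{u\in Y}D_u$ and
\[
 N_Y(t)=\int\|D_YX_\omega(t)\|\,d\omega.
\]
These functions are Lipschitz, and the right side of \eqref{eq:remainder}
is $N_\emptyset(t)-1$. For $w\in\cU$, let $Y_w$ be the set of $u\in Y$
whose support meets that of $w$. We have
$\Ad_u\ad_w=\chi_{uw}\ad_w\Ad_u$ with a phase $\chi_{uw}$, equal to one
when the supports are disjoint. Consequently
\[
 [D_Y,\ad_w]=\ad_w\Bigl(\prod_{u\in Y_w}(\chi_{uw}\Ad_u-\mathrm{id})
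 -D_{Y_w}\Bigr)D_{Y\setminus Y_w}.
\]
This vanishes if $Y_w=\emptyset$. Otherwise the identity
$\|\ad_wO\|=\|D_wO\|$ gives
\[
 \|[D_Y,\ad_w]O\|\le2^{|Y_w|+1}\|D_{(Y\setminus Y_w)\cup\{w\}}O\|,
\]
and $|Y_w|\le C$. Now
\[
 \frac d{dt}D_YX_\omega=i\ad_{H_t}D_YX_\omega+i[D_Y,\ad_{H_t}]X_\omega,
\]
and the first term generates isometries. Including the contribution of
the endpoint $s_n=t$, we get, almost everywhere,
\begin{equation}\label{eq:hierarchy}
 N_Y'\le C\sum_{\substack{w:\ \supp w\subset R_t\\ Y_w\ne\emptyset}}
 N_{(Y\setminus Y_w)\cup\{w\}}
 +C\sum_{u\in\partial_t}N_{Y\cup\{u\}}.
\end{equation}

\smallskip\noindent
\emph{A decreasing functional.}
Put
\[
 g_t(u)=e^{\dist(\supp u,A)-\ell/2-vt},\qquad
 g_t^Y=\prod_{u\in Y}g_t(u),\qquad
 \mathcal N(t)=\sum_Yg_t^YN_Y(t).
\]
Multiply \eqref{eq:hierarchy} by $g_t^Y$, sum over $Y$, and collect the
terms containing a given $N_{Y'}$.

In the first sum $w\in Y'$, and for each $w$ there are boundedly many
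choices of $Y_w$. Since $g_t(w)\le1$, $g_t(u)\le e^rg_t(w)$ for
$u\in Y_w$, and $Y_w\ne\emptyset$, we have $g_t^Y\le Cg_t^{Y'}$. In the
second sum $u\in Y'$ and $Y$ is $Y'$ or $Y'\setminus\{u\}$. Here
$g_t(u)\ge e^{-r}$, so again $g_t^Y\le Cg_t^{Y'}$. These constants do not
depend on $v$. Since the derivative of $g_t^{Y'}$ is $-v|Y'|g_t^{Y'}$,
\[
 \mathcal N'(t)\le\sum_{Y'}(C-v)|Y'|\,g_t^{Y'}N_{Y'}(t)\le0
\]
if $v$ is large enough.

At time zero, $N_Y\le2^{|Y|}$, and $N_Y=0$ unless every $u\in Y$ meets
$A$. Therefore
\[
 \mathcal N(t)\le(1+2e^{-\ell/2})^{|\cU|}\le1+C|\Lambda|e^{-\ell/2}.
\]
As $N_\emptyset\ge1$, inequality \eqref{eq:hierarchy} for $Y=\emptyset$
gives
\[
 N_\emptyset'\le C(\mathcal N-N_\emptyset)\le C|\Lambda|e^{-\ell/2}.
\]
So \eqref{eq:remainder} is at most $Ct|\Lambda|e^{-\ell/2}$. Apply this to
$X^*$ and take adjoints. Since $b_i$ commutes with $\alpha^0_{t,0}(a_i)$,
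both $\sum_ib_i\alpha_t(a_i)$ and $\sum_i\alpha_t(a_i)b_i$ lie within this
distance of the same operator.
\end{proof}

\section{Mutual information at large distances}
\label{sec:large}

\begin{proof}[Proof of \eqref{eq:MI-a}]
\emph{A test projection.}
For $R\in\{A,B,M\}$ and integers $i\ge0$, let $\Pi^R_i$ be the spectral
projection of $\rho_R$ onto $(e^{-i-1},e^{-i}]$. Put
\[
 \psi_{ijk}=\Pi_i^A\Pi_j^B\Pi_k^M\psi,\qquad p_{ijk}=\|\psi_{ijk}\|^2.
\]
The $p_{ijk}$ sum to one, and
\begin{equation}\label{eq:bins}
 I(A:B)\le2+\sum_{i,j,k}p_{ijk}(i+j-k).
\end{equation}
We have $p_{ijk}\le q^{|\Lambda|}e^{-\max(i,j,k)}$, so the triples with
$\max(i,j,k)>2|\Lambda|\log q$ contribute at most $C$. There are at most
$C|\Lambda|^3$ other triples, and those among them with
$p_{ijk}<|\Lambda|^{-4}$ also contribute at most $C$. It suffices to bound
$i+j-k$ for a triple with $p_{ijk}\ge|\Lambda|^{-4}$.

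Fix such a triple. Let $X$ be the support projection of the reduced
operator of $\psi_{ijk}$ on $\cH_A\otimes\cH_B$. Then
\[
 X\le\Pi_i^A\otimes\Pi_j^B,\qquad
 \Tr X\le\operatorname{rank}\Pi_k^M\le e^{k+1},\qquad
 \langle\psi,X\psi\rangle\ge\|X\Pi_k^M\psi\|^2=p_{ijk}.
\]
Write $X=\sum_la_l\otimes b_l$ with $a_l=\Pi^A_ia_l\Pi^A_i$ and
$b_l=\Pi^B_jb_l\Pi^B_j$. Define the entire functions
\[
 G_+(z)=\sum_l\langle\psi,b_le^{izH}a_l\psi\rangle,\qquad
 G_-(z)=\sum_l\langle\psi,a_le^{-izH}b_l\psi\rangle.
\]
They agree at zero, where $G_\pm(0)\ge p_{ijk}$.

On operators $a=\Pi^A_ia\Pi^A_i$ with the Hilbert--Schmidt norm, the maps
$a\mapsto a\psi$ and $a\mapsto a^*\psi$ have norm at most $e^{-i/2}$. The
corresponding maps for $b$ have norm at most $e^{-j/2}$. Taking the
tensor product of two such maps gives
\[
 \Bigl\|\sum_l|a_l\psi\rangle\langle b_l^*\psi|\Bigr\|_{\fS_2}
 \le e^{-(i+j)/2}\|X\|_{\fS_2},
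\]
and likewise with $a_l,b_l$ interchanged. By the Cauchy--Schwarz
inequality,
\begin{equation}\label{eq:G}
 |G_\pm(z)|\le e^{(k+1-i-j)/2}\,e^{F(2|\Im z|)/2}
 \qquad(\pm\Im z\ge0).
\end{equation}
Put $\tau=\ell/(4v)$. Since $H\psi=0$, Proposition~\ref{prop:LR} gives
\begin{equation}\label{eq:jump}
 |G_+(t)-G_-(t)|\le C|t|\,|\Lambda|e^{-\ell/2}\qquad(-\tau\le t\le\tau).
\end{equation}

\smallskip\noindent
\emph{Cauchy's formula.}
For $\lambda\ge2$, let
\[
 \widetilde G_\pm(w)=e^{-\lambda(\cosh2mw-1)}\,G_\pm(\tau\tanh w).
\]
These functions decay rapidly in the strip $|\Im w|\le\theta$. Apply
Cauchy's theorem to $\widetilde G_\pm(w)/w$ in the upper and lower halves
of the strip, respectively, with a half residue at zero in each. This
gives
\[
 2\pi i\,G_+(0)=\int_{\R-i\theta}\frac{\widetilde G_-}{w}\,dw
 -\int_{\R+i\theta}\frac{\widetilde G_+}{w}\,dw
 +\int_\R\frac{\widetilde G_+-\widetilde G_-}{w}\,dw.
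\]
At $w=t\pm i\theta$ the exponential factor has modulus
$\exp(\lambda-\frac\lambda2\cosh2mt)$. By \eqref{eq:contour}, the last
factor in \eqref{eq:G} is at most $\exp(C_1F_m(\ell)\cosh2mt)$ there.
Choose $\lambda=2+2C_1F_m(\ell)$. On the real axis the exponential factor
is at most $e^{-t^2}$, and \eqref{eq:jump} applies. We obtain
\[
 |\Lambda|^{-4}\le p_{ijk}
 \le Ce^\lambda e^{(k-i-j)/2}+C\ell\,|\Lambda|e^{-\ell/2}.
\]
For $\ell\ge C\log|\Lambda|$ with $C$ large, the last term is at most
$\frac12|\Lambda|^{-4}$. Hence $i+j-k\le2\lambda+C\log|\Lambda|$, and
\eqref{eq:bins} gives \eqref{eq:MI-a}.
\end{proof}

\section{Mutual information at all distances}
\label{sec:all}

\subsection{An exchange identity at complex time}

If propagation were strictly local, $\langle\psi,be^{sH}a\psi\rangle$
would equal $\langle\psi,ae^{-sH}b\psi\rangle$ for small $s$. The next
lemma is an exact substitute, with an error whose logarithm is small per
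site.

\begin{lemma}[Exchange identity]\label{lem:exchange}
There are constants $s_0,C>0$ with the following property. Let $k\ge1$ be
an integer, let $\dist(A,B)>kr$, and put $\cK=\exp(C|\Lambda|e^{-k})$.
For each pair of monomials $\bu=(u_1,u_2)$ there are a number
$\pi_\bu\ge0$ and operators $Y_\bu(s)$, defined for complex $|s|\le s_0$,
such that
\[
 \sum_\bu\pi_\bu\le\cK,\qquad\|Y_\bu(s)\|\le\cK e^{-|u_1|-|u_2|},
\]
and, for all operators $a$ on $\cH_A$ and $b$ on $\cH_B$,
\begin{equation}\label{eq:exchange}
 \langle\psi,be^{sH}a\psi\rangle
 =\sum_\bu\pi_\bu\,
 \langle\psi,u_1a\,e^{-sH}Y_\bu(s)\,b\,u_2\psi\rangle.
\end{equation}
\end{lemma}

\begin{proof}
Let $H_R$ consist of the constant term of $H$ and the terms supported in
$R$. Put $\tau^R_s(O)=e^{sH_R}Oe^{-sH_R}$ and $\tau_s=\tau_s^\Lambda$. For
a power series $O(s)=\sum_{u,i}O_{u,i}s^iu$, define the submultiplicative
norms
\[
 \|O\|_{\nu,\sigma}=\sum_{u,i}|O_{u,i}|\,\sigma^ie^{\nu|u|}.
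\]
Each term in a nested commutator must meet the support of the preceding
ones. As in \cite[Section~6.2.1]{BR}, this gives
\[
 \|\ad_{H_R}^i(u)\|_{\nu,\sigma}
 \le e^{\nu|u|}\prod_{l=0}^{i-1}2J'e^{\nu n_0}(|u|+ln_0).
\]
Fix $\sigma=(4J'n_0e^{4n_0})^{-1}$. Summing the binomial series shows that
$\|\tau^R_{\pm s}(u)\|_{\nu,\sigma}\le e^{\nu|u|}2^{|u|/n_0}$ for
$\nu\le4$. Thus
\begin{equation}\label{eq:tau}
 \|\tau^R_{\pm s}(O)\|_{\nu,\sigma'}\le\|O\|_{\nu+1,\sigma'}
 \qquad(0\le\nu\le4,\ \sigma'\le\sigma).
\end{equation}

Let $H_1=H-H_{M\cup B}=H_{A\cup M}-H_M$ be the sum of the terms meeting
$A$, and put
\[
 W(s)=e^{sH}e^{-sH_{M\cup B}}e^{sH_M}e^{-sH_{A\cup M}}.
\]
Differentiation gives $W'=VW$, where
\[
 V(s)=\tau_s\,\tau_{-s}^{M\cup B}\bigl(\tau_s^{M\cup B}-\tau_s^M\bigr)(H_1).
\]
By \eqref{eq:tau}, $\|V\|_{2,\sigma}\le2\|H_1\|_{5,\sigma}\le C|\Lambda|$.
Since $\dist(A,B)>kr$, we have
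$\ad^i_{H_{M\cup B}}H_1=\ad^i_{H_M}H_1$ for $i<k$. So $V(s)=O(s^k)$. With
$s_0=\sigma/e$, it follows that $\|V\|_{2,s_0}\le C|\Lambda|e^{-k}$, and
the Dyson series give
\begin{equation}\label{eq:W}
 \|W^{\pm1}\|_{2,s_0}\le\exp(C|\Lambda|e^{-k}).
\end{equation}

Consider spins first. The operator $\tilde a=\tau_s^{A\cup M}(a)$ lies in
$\cA_{A\cup M}$, and $\tau_s(a)=W\tilde aW^{-1}$. Expand
$W=\sum_uW_u(s)u$ and split $u=u'u''$, with $u'$ supported in $A\cup M$
and $u''$ in $B$. Using $H\psi=0$, we get
\begin{align*}
 \langle\psi,be^{sH}a\psi\rangle
 &=\sum_uW_u\,\langle\psi,b\,u'u''\tilde a\,W^{-1}\psi\rangle
 =\sum_uW_u\,\langle\psi,u'\tilde a\,b\,u''W^{-1}\psi\rangle\\
 &=\sum_uW_u\,\bigl\langle\psi,\tau_{-s}(u'W^{-1})\,a\,e^{-sH}W\,b\,
 (u''W^{-1})\psi\bigr\rangle.
\end{align*}
In the last step we substituted $\tilde a=W^{-1}e^{sH}ae^{-sH}W$. Now
expand
\[
 \sum_uW_u\,\tau_{-s}(u'W^{-1})\otimes u''W^{-1}
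 =\sum_\bu\lambda_\bu(s)\,u_1\otimes u_2,
\]
and put $\pi_\bu=e^{|u_1|+|u_2|}\sup_{|s|\le s_0}|\lambda_\bu(s)|$. By
\eqref{eq:tau},
\[
 \sum_\bu\pi_\bu\le\|W\|_{2,s_0}\|W^{-1}\|_{2,s_0}^2.
\]
Take $Y_\bu=\pi_\bu^{-1}\lambda_\bu W$, or zero if $\pi_\bu=0$. The stated
bounds follow from \eqref{eq:W}.

For fermions, the only change occurs when $u''$ is odd, which is
equivalent to $u_2$ being odd. Then $u''\tilde a=\Theta\tilde a\Theta u''$,
where $\Theta$ is the total parity and
$\Theta\tilde a\Theta\in\cA_{A\cup M}$. Moving the first $\Theta$ onto
$\psi$ gives a sign that is the same for all these terms. We therefore
replace $W$ by $\pm W\Theta$ in $Y_\bu$ for odd $u_2$.
\end{proof}

\subsection{Layers and typical subspaces}

Let $p,k\ge1$ be integers with $\dist(A,B)>pkr$, and put
\[
 A_j=\{x:\dist(x,A)\le jkr\},\qquad S_j=S(A_j)\qquad(0\le j\le p).
\]
Enlarging $B$ can only increase $I(A:B)$, so we assume $B=A_p^c$. We order
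the sites by their distance from $A$. Let $\rho_j,\rho_j'$ be the reduced
density matrices on $A_j,A_j^c$; both have entropy $S_j$.

For $1\le j\le p$, apply Lemma~\ref{lem:exchange} to the pair
$A_{j-1},A_j^c$. With the resulting weights, define
\[
 \tilde\rho_{j-1}=\sum_\bu\pi_\bu\Tr_{A_{j-1}^c}
 |u_1^*\psi\rangle\langle u_1^*\psi|,\qquad
 \tilde\rho_j'=\sum_\bu\pi_\bu\Tr_{A_j}|u_2\psi\rangle\langle u_2\psi|.
\]
Put $\tilde\rho_p=0$ and $\tilde\rho_0'=0$. All these operators are
positive and have trace at most $\cK$.

We now take $n$ copies of the system. Let $\Psi=\psi^{\otimes n}$, and let
$\mathbf H$ be the sum of the $n$ Hamiltonians. Fix $\eta>0$. The
\emph{typical subspace} of $\rho^{\otimes n}$, for a density matrix $\rho$
of entropy $S$, is its spectral subspace for
$[e^{-n(S+\eta)},e^{-n(S-\eta)}]$. Its weight tends to one as
$n\to\infty$, by the law of large numbers.

Let $\Pi_j$ project onto the intersection of the typical subspace of
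$\rho_j^{\otimes n}$ with the spectral subspace
\begin{equation}\label{eq:good}
 \tilde\rho_j^{\otimes n}\le\cK^ne^{-n(S_j-2\eta)}.
\end{equation}
The latter has codimension at most $e^{n(S_j-2\eta)}$, so taking the
intersection loses weight at most $e^{-n\eta}$. Define $\Pi_j'$ in the
same way from $\rho_j'$ and $\tilde\rho_j'$. Then
\begin{equation}\label{eq:weight}
 \|\Pi_j\Psi-\Psi\|+\|\Pi_j'\Psi-\Psi\|\longrightarrow0
 \qquad(n\to\infty).
\end{equation}
Put $P_j=\Pi_j\otimes\Pi_j'$. The product $P_jP_{j-1}$ is the transfer
operator of the $j$th layer.

\begin{lemma}[Lower bound for the product]\label{lem:lower}
For all sufficiently large $n$,
\[
 \|P_p\cdots P_0\|_{\fS_2}^2\ge\tfrac12e^{n(I(A:B)-3\eta)}.
\]
\end{lemma}

\begin{proof}
The projection $\Pi_j'$ commutes with $\Pi_i$ for $i\le j$. Hence
$P_p\cdots P_0=\mathbf L^*\mathbf R$, where
$\mathbf L=\Pi_0\cdots\Pi_p$ acts on the copies of $A\cup M$ and
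$\mathbf R=\Pi_p'\cdots\Pi_0'$ on those of $M\cup B$. By typicality,
\[
 \mathbf L\mathbf L^*\ge e^{n(S_p-\eta)}\,
 \mathbf L\rho_p^{\otimes n}\mathbf L^*,\qquad
 \mathbf R\mathbf R^*\ge e^{n(S_0-\eta)}\,
 \mathbf R(\rho_0')^{\otimes n}\mathbf R^*.
\]
Let $\mu,\mu'$ be the reduced operators of $\mathbf L\Psi,\mathbf R\Psi$
on the copies of $M$. Then
\[
 \|\mathbf L^*\mathbf R\|_{\fS_2}^2
 =\Tr_M\bigl[(\Tr_A\mathbf L\mathbf L^*)(\Tr_B\mathbf R\mathbf R^*)\bigr]
 \ge e^{n(S_0+S_p-2\eta)}\Tr(\mu\mu').
\]
By \eqref{eq:weight}, both $\mu$ and $\mu'$ differ from
$\rho_M^{\otimes n}$ by $o(1)$ in trace norm. Let $\Pi_M$ project onto the
typical subspace of $\rho_M^{\otimes n}$. The Powers--St\o rmer inequality
$\|\mu^{1/2}-\rho^{1/2}\|_{\fS_2}^2\le\|\mu-\rho\|_{\fS_1}$ \cite{PSt}
implies that $\Tr(\Pi_M\mu^{1/2}\mu'^{1/2})\to1$. On the other hand,
\[
 |\Tr(\Pi_M\mu^{1/2}\mu'^{1/2})|^2\le\Tr\Pi_M\,\Tr(\mu\mu')
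 \le e^{n(S(M)+\eta)}\Tr(\mu\mu').
\]
Since $I(A:B)=S_0+S_p-S(M)$, the lemma follows.
\end{proof}

\begin{lemma}[Upper bound for one layer]\label{lem:upper}
For $1\le j\le p$ and every $n$,
\[
 \frac{2p}n\log\|P_jP_{j-1}\|_{\fS_{2p}}\le CF_m(p)+\mathcal E,\qquad
 \mathcal E=4p\log\cK+2q^2|\Lambda|e^{-2p}+6p\eta.
\]
\end{lemma}

\begin{proof}
Put $T(s)=P_je^{s\mathbf H}P_{j-1}$. We claim that
\begin{equation}\label{eq:T}
 \frac{2p}n\log\|T(s)\|_{\fS_{2p}}\le F(2p|\Re s|)+\mathcal E
 \qquad(|s|\le s_0).
\end{equation}
For $\Re s\le0$, this follows by dropping the projections. Suppose that
$\Re s\ge0$.

Let $\xi\in\operatorname{Ran}P_{j-1}$. On $\operatorname{Ran}\Pi'_{j-1}$,
the Schmidt coefficients of $\Psi$ are at least $e^{-n(S_{j-1}+\eta)/2}$.
Dividing by them gives an operator $a_\xi$ on the copies of $A_{j-1}$,
linear in $\xi$, such that
\[
 a_\xi\Psi=\xi,\qquad\Pi_{j-1}a_\xi=a_\xi,\qquad
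 \|a_\xi\|_{\fS_2}^2\le e^{n(S_{j-1}+\eta)}\|\xi\|^2.
\]
Likewise, each $\zeta\in\operatorname{Ran}P_j$ equals $b_\zeta^*\Psi$,
where $b_\zeta^*=\Pi_j'b_\zeta^*$ acts on the copies of $A_j^c$ and
$\|b_\zeta\|_{\fS_2}^2\le e^{n(S_j+\eta)}\|\zeta\|^2$.

Both sides of \eqref{eq:exchange} are bilinear in $(a,b)$, so its $n$th
tensor power holds for arbitrary operators on the copies. From now on
$\bu$ is an $n$-tuple of pairs, and $\pi_\bu,Y_\bu,u_1,u_2$ denote the
corresponding products and tensor products. Then
\[
 \langle\zeta,e^{s\mathbf H}\xi\rangle
 =\Bigl\langle U_1\xi,\ \bigoplus_\bu e^{-s\mathbf H}Y_\bu(s)\;
 U_2\zeta\Bigr\rangle,
\]
with the antilinear maps
\[
 U_1\xi=\bigl(\pi_\bu^{1/2}a_\xi^*u_1^*\Psi\bigr)_\bu,\qquad
 U_2\zeta=\bigl(\pi_\bu^{1/2}b_\zeta u_2\Psi\bigr)_\bu.
\]
By \eqref{eq:good},
\[
 \|U_1\xi\|^2=\Tr\bigl(a_\xi^*\tilde\rho_{j-1}^{\otimes n}a_\xi\bigr)
 \le\cK^ne^{3n\eta}\|\xi\|^2,
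\]
and $U_2$ obeys the same bound. Summing over monomials site by site,
\[
 \Bigl\|\bigoplus_\bu e^{-s\mathbf H}Y_\bu(s)\Bigr\|_{\fS_{2p}}^{2p}
 \le\Bigl[e^{F(2p\Re s)}\,\cK^{2p}\,
 (1+q^2e^{-2p})^{2|\Lambda|}\Bigr]^n.
\]
Together these estimates prove \eqref{eq:T}.

The function $\phi(w)=\frac{2p}n\log\|T(is_0\tanh w)\|_{\fS_{2p}}$ is
subharmonic near the strip $|\Im w|\le\theta$ and bounded above on it.
The Poisson inequality for the strip gives
\[
 \phi(0)\le\int_\R\frac{\phi(t+i\theta)+\phi(t-i\theta)}
 {4\theta\cosh3mt}\,dt,
\]
where the two kernels have total mass one. By \eqref{eq:T} and
\eqref{eq:contour}, $\phi(t\pm i\theta)\le Ce^{2m|t|}F_m(p)+\mathcal E$.
The integral converges, and the lemma follows.
\end{proof}

\subsection{Completion of the estimate}

\begin{proof}[Proof of \eqref{eq:MI-b}]
H\"older's inequality gives
\[
 \|P_p\cdots P_0\|_{\fS_2}\le\prod_{j=1}^p\|P_jP_{j-1}\|_{\fS_{2p}}.
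\]
Insert Lemmas~\ref{lem:lower} and~\ref{lem:upper}. Let $n\to\infty$ and
then $\eta\downarrow0$, with $\Lambda$ fixed. We obtain
\[
 I(A:B)\le CF_m(p)+C|\Lambda|\bigl(pe^{-k}+e^{-2p}\bigr).
\]
For large $\ell$, take $k=\lceil(m+1)\log\ell\rceil$ and
$p=\lfloor(\ell-1)/(kr)\rfloor\ge c\beta_\ell$. The last term is then at
most $C|\Lambda|\ell^{-m}$, and \eqref{eq:Fm} bounds both terms by
$CF_m(\beta_\ell)$. For bounded $\ell$, use $I(A:B)\le|\Lambda|\log q$ and
\eqref{eq:Fm}.
\end{proof}

\section{Global entropy bounds}
\label{sec:global}

Put $\cI(0)=|\Lambda|\log q$. For $\ell\ge1$, let $\cI(\ell)$ be the
maximum of $I(A:B)$ over pairs with $\dist(A,B)\ge\ell$, where empty sets
are allowed. This sequence is nonincreasing.

\begin{proposition}[Doubling]\label{prop:doubling}
If $f:\Lambda\to\Z$ is $1$-Lipschitz and $w$ is a power of two, then
\begin{equation}\label{eq:array}
 \Sigma(w):=\sum_{t\bmod3w}S\bigl(\{f\in[t,t+w)+3w\Z\}\bigr)
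 \le6\sum_{0\le\ell\le w/2}\cI(\ell).
\end{equation}
For $f$ and $L$ as in Theorem~\ref{thm:main},
\begin{equation}\label{eq:coarea}
 \int_\R S(\{f\le t\})\,dt\le6\sum_{\ell=0}^L\cI(\ell).
\end{equation}
\end{proposition}

\begin{proof}
For $t\in\Z$, let
\[
 A=\{f\in[t,t+2w)+6w\Z\},\qquad B=\{f\in[t+3w,t+5w)+6w\Z\}.
\]
These sets are at distance at least $w$, and the complement of their union
is
\[
 M=\{f\in[t+2w,t+3w)+3w\Z\}.
\]
Thus $S(A)+S(B)\le S(M)+\cI(w)$. Summing over $t$ modulo $6w$ and dividing
by two, we get
\[
 \Sigma(2w)\le\Sigma(w)+3w\,\cI(w).
\]
Since $\Sigma(1)\le\cI(0)$ and $w\,\cI(w)\le2\sum_{w/2<\ell\le w}\cI(\ell)$,
iteration proves \eqref{eq:array}.

For integer-valued $f$, choose $w$ with $L<w\le2L$. If
$\min f\le t\le\max f$, then
$\{f\le t\}=\{f\in(t-w,t]+3w\Z\}$. So \eqref{eq:array} gives
$\sum_{t\in\Z}S(\{f\le t\})\le6\sum_{\ell\le L}\cI(\ell)$. For general $f$,
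apply this to the $1$-Lipschitz function $\lceil f-s\rceil$ and integrate
over $s\in[0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use \eqref{eq:coarea} and Theorem~\ref{thm:MI} with $m=2$. Since the
graph is connected, we may assume $L\le|\Lambda|$.

For \eqref{eq:main-a}, bound the terms with $\ell<C\log|\Lambda|$ by
$\cI(0)$ and the others by \eqref{eq:MI-a}. By \eqref{eq:Fm},
\[
 \sum_{\ell=1}^LF_2(\ell)
 \le2\int_0^LF(\beta)\,\beta\sum_{\ell\ge\beta}\ell^{-2}\,d\beta
 \le4\int_0^LF(\beta)\,d\beta.
\]

For \eqref{eq:main-b}, use \eqref{eq:MI-b} and $\cI(0)\le CF_2(\beta_1)$.
The sequence $\beta_\ell$ is increasing, and at most $Cx\log(x+2)$ positive
integers satisfy $\beta_\ell\le x$. A dyadic decomposition therefore gives
$\beta\sum_{\beta_\ell\ge\beta}\beta_\ell^{-2}\le C\log(\beta+2)$. Hence
\[
 \sum_{\ell=1}^LF_2(\beta_\ell)
 \le C\int_0^{\beta_L}F(\beta)\log(\beta+2)\,d\beta.\qedhere
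\]
\end{proof}

\section{Regions of the torus}
\label{sec:torus}

Let $\Lambda=\Z_N^d$. We may assume that $N$ is large. The function
$\bar S$ inherits \eqref{eq:SSA}, the bounds by $\cI$, and
Proposition~\ref{prop:doubling}. In particular, it is subadditive under
both unions and intersections. Put
\[
 \mathcal T=\frac1N\sum_{\ell=0}^N\cI(\ell).
\]

\begin{lemma}[Macroscopic regions]\label{lem:macro}
Every box $Q$ satisfies $\bar S(Q)\le C\mathcal T$. For fixed $\Omega$,
$\bar S(\Omega_N)\le C\mathcal T$.
\end{lemma}

\begin{proof}
Let $|x_i|$ be the distance from $x_i$ to zero in $\Z_N$. By
\eqref{eq:coarea} with $f=|x_i|$, some slab normal to the $i$th axis, of
width between $N/8$ and $N/2$, has $\bar S\le C\mathcal T$. Every thinner
parallel slab is the intersection of two of its translates. Every slab is
a union of boundedly many thin ones, and a box is the intersection of $d$
slabs. This proves the first assertion.

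Partition $\Lambda$ into a bounded number of boxes $Q$ of side at most
$N/8$. If they are small enough, each $\Omega_N\cap Q$ is empty, equal to
$Q$, or of the form $Q\cap\{\Phi\le0\}$, with
\[
 \Phi(x)=\pm x_i-g\bigl((x_l)_{l\ne i}\bigr)
\]
for some $i$. Here $\Phi$ is integer-valued and has a Lipschitz constant
$\kappa$ depending only on $\Omega$. Extend $\Phi/\kappa$ from the box
$\bigcup_{0\le t\le N/8}(Q\pm\lfloor t\rfloor e_i)$ to a $1$-Lipschitz
function $f$ on $\Lambda$. For $0\le t\le N/8$,
\[
 (\Omega_N\cap Q)\pm\lfloor t\rfloor e_i
 =(Q\pm\lfloor t\rfloor e_i)\cap\{f\le t/\kappa\}.
\]
Hence $\bar S(\Omega_N\cap Q)\le\bar S(Q)+\bar S(\{f\le t/\kappa\})$.
Average over $t$ and use \eqref{eq:coarea} with $L=dN$. Since $\cI$ is
nonincreasing, the result is at most $C\mathcal T$. Summing over $Q$
completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torus}]
Fix $m\ge\gamma$. By \eqref{eq:MI-b} and \eqref{eq:hyp},
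\begin{equation}\label{eq:I-power}
 \cI(\ell)\le CN^d\beta_\ell^{-\gamma}+C\Gamma\qquad(1\le\ell\le N).
\end{equation}
If $\gamma>1$, then $\sum_\ell\beta_\ell^{-\gamma}<\infty$, and so
$\mathcal T\le C(N^{d-1}+\Gamma)$. If $\gamma\le1$, use $\cI(0)$ for
$\ell<C\log N$ and \eqref{eq:MI-a} otherwise. This gives
\[
 \mathcal T\le CN^{d-1}\log N+CN^{d-1}\sum_{\ell=1}^N\ell^{-\gamma}
 +C\Gamma.
\]
In each case Lemma~\ref{lem:macro} gives the stated bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cubes}]
We prove that
\begin{equation}\label{eq:cube}
 \bar S(Q_L)\le CN^{-d}\sum_{\ell=0}^N(L+\ell)^{d-1}\cI(\ell).
\end{equation}
Inserting \eqref{eq:I-power} then gives both assertions.

Choose a power of two $w$ with $L\le w<2L$. If $w>N/16$, then
\eqref{eq:cube} follows from Lemma~\ref{lem:macro}. Otherwise $Q_L$ is the
intersection of two translates of $Q_w$, and it suffices to bound
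$\bar S(Q_w)$.

Let $O=\{0,\dots,\lfloor N/2\rfloor\}^d$. By \eqref{eq:array} with
$f=|x_i|$, there are $t_1,\dots,t_d$ such that
\[
 Y=O\cap\bigcap_{i=1}^d\{|x_i|\in[t_i,t_i+w)+3w\Z\}
\]
satisfies $\bar S(Y)\le CN\mathcal T/w$. The set $Y$ is the union of the
boxes
\[
 Y_\alpha=O\cap\bigl(t+3w\alpha+[0,w)^d\bigr),\qquad\alpha\in\Z^d.
\]
At least $c(N/w)^d$ of them are translates of $Q_w$.

At stage $j\ge0$, group these boxes according to $\alpha\bmod2^j$. Each of
the $2^{jd}$ groups splits into $2^d$ groups of the next stage, at mutual
distance at least $2^jw$. Their entropies add up to at most the entropy of
the original group plus $2^d\cI(2^jw)$. Once $2^jw>N$, each group contains
at most one box. Therefore
\[
 c(N/w)^d\,\bar S(Q_w)\le\sum_\alpha\bar S(Y_\alpha)
 \le\frac{CN\mathcal T}w+\sum_{j:\,2^jw\le N}2^{(j+1)d}\,\cI(2^jw).
\]
Since $R^d\,\cI(R)\le C\sum_{R/2<\ell\le R}\ell^{d-1}\cI(\ell)$, this gives
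\eqref{eq:cube}.
\end{proof}

\section{Examples attaining the bounds}
\label{sec:examples}

In both examples $N$ is even and $X$ is a slab of width $N/2$ normal to
the first axis.

\begin{example}[A Fermi surface]
Take one fermionic mode per site, $N\equiv2\pmod4$, and
\[
 H=\sum_x\bigl(c_x^*c_{x+e_1}+c_{x+e_1}^*c_x\bigr)-E_0.
\]
The system consists of $N^{d-1}$ independent half-filled rings. Summing
over the $N$ momenta of a ring,
\[
 F(\beta)=N^{d-1}\sum_k\log\bigl(1+e^{-2\beta|\cos k|}\bigr)
 \le CN^d/\beta.
\]
So \eqref{eq:hyp} holds with $\gamma=1$ and $\Gamma=0$. The entropy of a
half ring is at least its particle-number variance,
\[
 \sum_{x=1}^{N/2}\ \sum_{y=N/2+1}^{N}
 \frac{\sin^2(\pi(x-y)/2)}{N^2\sin^2(\pi(x-y)/N)}\ge c\log N.
\]
Thus $\bar S(X)\ge cN^{d-1}\log N$.
\end{example}

\begin{example}[Sublinear thermal entropy]
Let $q=2$ and $0<\gamma<1$. Choose $D\subset\Lambda$ invariant under
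translation by $\frac N2e_1$, with $|D|\asymp N^{d-\gamma}$. Let
$H=\sum_{x\notin D}|1\rangle\langle1|_x$. Then
\[
 F(\beta)\le N^de^{-\beta}+|D|\log2\le CN^d\beta^{-\gamma}
 \qquad(0<\beta\le N).
\]
Take the ground state in which each $x\in D$ forms a Bell pair with
$x+\frac N2e_1$. Every translate of $X$ separates every pair, so
$\bar S(X)=\frac12|D|\log2\asymp N^{d-\gamma}$.
\end{example}

\end{document}
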